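# Configuration spaces of Euclidean space are not formal in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ and every prime $p$, the mod $p$ cochain algebra of the ordered configuration space of $k$ points in $\mathbb R^n$ is not formal once $k\ge(p-1)(4n-6)+6$. Previously, non-formality was known only for $n=p=2$. In the plane we obtain the exact answer over every commutative ring. We also determine when a pure braid group has a multiplicative universal finite type invariant.

## 1. Introduction

Let $X_k=\mathrm{Conf}_k(\mathbb R^n)$ be the space of ordered $k$-tuples of distinct points, with $n\ge2$. A space is *formal over* a commutative ring $R$ if its singular cochain algebra is connected to its cohomology by quasi-isomorphisms of associative dg $R$-algebras. Salvatore [Sa] asked whether $X_k$ is formal over $\mathbb Z$ or in positive characteristic.

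### Previous results

- $X_k$ is formal in characteristic zero: Arnold [Ar] for $n=2$, and Kontsevich [Kon] and Lambrechts–Volić [LV] in general.
- Salvatore [Sa] proved that $X_k$ is formal over every ring if $k\le n$ or $(k,n)=(3,2)$. He also proved that $\mathrm{Conf}_k(\mathbb R^2)$ is not formal over $\mathbb F_2$ for $k\ge4$. He left the general case $k>n$ open.
- Cirici–Horel [CH], Drummond-Cole–Horel [DH] and Boavida de Brito–Horel [BH] proved partial formality at a prime $p$. For $n\ge3$, the mod $p$ cochain algebra is formal through degree $(n-1)(p-2)$ [BH, Theorem D]. This covers all the cohomology when $k\le p-1$.

I know of no earlier non-formality result for $X_k$ with $n\ge3$ or with $p$ odd. The mod 2 differential found by Marino–Salvatore [MS] for knots in $\mathbb R^3$ concerns the maps between different $X_k$, rather than the cochain algebra of one of them.

### New results

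**Theorem A.** *Let $n\ge2$, and let $p$ be a prime that is not invertible in $R$. If*
$$k\ \ge\ (p-1)(4n-6)+6, \tag{1}$$
*then $\mathrm{Conf}_k(\mathbb R^n)$ is not formal over $R$. In particular, it is not formal over $\mathbb Z$ or $\mathbb F_2$ for $k\ge4n$.*

Consequently, for each $n\ge2$, the spaces $\mathrm{Conf}_k(\mathbb R^n)$ are formal over $R$ for all $k$ if and only if $R$ is a $\mathbb Q$-algebra.

In the plane we find the exact threshold. Let $PB_k$ be the pure braid group, and let $\widehat U_k$ be the completed algebra of horizontal chord diagrams over $R$ (see §2). A *multiplicative expansion* is a homomorphism $PB_k\to\widehat U_k^\times$ sending each standard generator $A_{ij}$ to $1+t_{ij}+\cdots$. It is a multiplicative universal finite type invariant. Non-multiplicative universal invariants exist over $\mathbb Z$ [MW].

**Theorem B.** *The following are equivalent:*

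1. *$\mathrm{Conf}_k(\mathbb R^2)$ is formal over $R$.*
2. *$PB_k$ has a multiplicative expansion over $R$.*
3. *$k\le3$, or $R$ is a $\mathbb Q$-algebra.*

For $n\ge3$, I do not determine the exact threshold. Over $\mathbb Z$, the first non-formal $k$ lies between $n+1$ and $4n$.

### Method

Pelatt [Pe] constructs cycles in knot spaces by moving one strand at a time off a multiple point, along a sphere of directions. She matches the resulting boundary pieces in pairs and evaluates the cycle using Gauss maps.

One step of our proof resembles this construction, with points of a configuration in place of strands. We move an unused point off a given point along a sphere of directions. All boundary terms but one cancel in pairs, which gives a contracting homotopy and a vanishing theorem (§3).

Formality would produce a flat connection on $X_k$. The vanishing theorem extends it to $p$ more points, equivariantly for their cyclic permutations (§5). A Borsuk–Ulam argument shows that no such equivariant connection exists (§4).

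Several ingredients are borrowed. Formal connections are due to Chen and Kohno [Ko]. The graded group ring in §2 appears in Lehn–Sorger [LS]. Coning off with an unused letter is familiar from representation stability [CE]. Section 4 builds on F. Cohen's analysis of the $\mathbb Z/p$-action on $X_p$ [Co]. Section 6 is modelled on the rigidity of Dehn twists in the work of Ihara and Nakamura.

## 2. Flat connections

Degrees are cohomological, and tensor products and commutators follow the Koszul sign rule. For a finite set $S$, write $X_S$ for the space of configurations labelled by $S$.

### The algebras $A$ and $U$

The ring $A_S=H^*(X_S)$ is generated by the classes $\omega_{uv}=(-1)^n\omega_{vu}$ of degree $n-1$, pulled back along the Gauss maps. The relations are [Ar, Co]
$$\omega_{uv}^2=0,\qquad \omega_{uv}\omega_{vw}+\omega_{vw}\omega_{wu}+\omega_{wu}\omega_{uv}=0.$$
Write $A^i_S$ for the part of degree $i(n-1)$. It vanishes for $i\ge|S|$.

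The quadratic dual $U_S$ has generators $t_{uv}=(-1)^nt_{vu}$ of degree $2-n$. For distinct letters, its relations are
$$[t_{uv},t_{xy}]=0,\qquad [t_{uv},t_{uw}+t_{vw}]=0.$$
We grade it also by word *length*. The element $\omega=\sum_{\{u,v\}}\omega_{uv}\otimes t_{uv}$ has degree 1, is invariant under relabelling, and satisfies $\omega^2=0$.

Both algebras are graded by partitions of $S$. The partition of a monomial consists of the components of the graph formed by its edges.

The algebra $A_S$ is Koszul; see [Be] and [Sa, §2]. Over a field, this means that for $w>0$ the complex
$$0\to U_w^*\xrightarrow{\ \omega\ }A^1\otimes U_{w-1}^*\xrightarrow{\ \omega\ }\cdots\xrightarrow{\ \omega\ }A^w\to0 \tag{2}$$
is exact. Here subscripts denote length, and $U^*$ is the left module dual to the right regular module.

### The algebra $N$

Give a permutation $\sigma$ of $S$ the length $|S|-\#\{\text{cycles of }\sigma\}$. In the graded group ring $\mathrm{gr}\,\mathbb Z[\Sigma_S]$, the product of two permutations is their composite if their lengths add, and is zero otherwise.

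Multiplying $\sigma$ on either side by $(uv)$ merges the cycles of $u$ and $v$ if these are different, and gives zero otherwise. So a product of transpositions is nonzero exactly when its edges form a forest. Its cycles are then the components of that forest.

To handle signs, define a graded commutative ring $E$ with generators of degree $2-n$:

- For $n$ even, $E=\mathbb Z[\varepsilon]$ and $\varepsilon_{uv}=\varepsilon$.
- For $n$ odd, $E=\Lambda(e_u:u\in S)$ and $\varepsilon_{uv}=e_u-e_v$.

Up to sign, the product of the $\varepsilon_{uv}$ over a forest depends only on its components. Let $E_\sigma$ be the span of this product when the components are the cycles of $\sigma$.

Let $N_S\subset E\otimes\mathrm{gr}\,\mathbb Z[\Sigma_S]$ be the subalgebra generated by the elements $s_{uv}=\varepsilon_{uv}\cdot(uv)$. Then
$$N_S=\bigoplus_\sigma E_\sigma\,\sigma .$$
Since $\varepsilon_{uv}\varepsilon_{uw}=\varepsilon_{uv}\varepsilon_{vw}$, and $(uv)$ commutes with $(uw)+(vw)$, the assignment $t_{uv}\mapsto s_{uv}$ defines a surjection $U_S\to N_S$. The image of $\omega$ is
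$$\omega=\sum_{\{u,v\}}a_{uv}\,(uv),\qquad a_{uv}=\omega_{uv}\otimes\varepsilon_{uv}.$$
The $a_{uv}=a_{vu}$ are elements of degree 1 in the graded commutative ring $A_S\otimes E$.

For $L\subset S$, the inclusion $N_L\subset N_S$ has an algebra retraction $N_S\to N_L$. It kills the permutations that move a letter outside $L$. We use the same symbols for all these algebras after changing coefficients.

### Connections

Let $V$ be $U_S$, $N_S$, or a quotient of one of them by all lengths above some positive bound. Let $V^+$ be its part of positive length. A *flat $V$-connection* is an element $\alpha=\alpha_1+\alpha_2+\cdots$ of degree 1 in $C^*(X_S)\,\widehat\otimes\,V^+$, graded by length, such that
$$d\alpha+\alpha^2=0,\qquad [\alpha_1]=\omega .$$

The next lemma is the standard invariance of Maurer–Cartan elements (compare [GM]).

**Lemma 1.** *If $X_S$ is formal over $R$, it has a flat $U_S$-connection over $R$.*

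*Proof.* The element $\omega$ solves the equation in cohomology. Solutions can be pushed forward along dg algebra maps, so it suffices to lift a solution $\alpha'$ along a quasi-isomorphism $f$, preserving its leading class.

Suppose that $\alpha$ solves the equation and satisfies $f\alpha=\alpha'$ in lengths less than $r$. The length $r$ part $\Omega_r$ of $d\alpha+\alpha^2$ is a cocycle, and $f\Omega_r=d(f\alpha_r-\alpha'_r)$.

Since $f$ is a quasi-isomorphism and $U_r$ is free, we can change $\alpha_r$ to make $\Omega_r=0$. Adding a cocycle, we can also arrange that $f\alpha_r-\alpha'_r=d\gamma$. Now replace $\alpha'$ by the solution
$$(1+\gamma)^{-1}\alpha'(1+\gamma)+(1+\gamma)^{-1}d\gamma,$$
which has the same leading class, and continue by induction. ∎

If $p$ is not invertible in $R$, then $R$ maps to a field of characteristic $p$. Theorem A therefore follows from Lemma 1 and the next statement.

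**Theorem C.** *Let $K$ be a field of characteristic $p$, and let $\ell=(p-1)(n-1)+2$. If $k=|L|$ satisfies (1), then $X_L$ has no flat connection over $K$ with values in $N_L/(N_L)_{>\ell}$.*

From now on, all coefficients lie in such a field $K$.

## 3. Resolving a point

Fix $0\in L\subset S$. Let $J\subset N_L$ be the ideal spanned by the permutations that move $0$. Give $A_S\otimes J$ the differential $D=[\omega,-]$. Explicitly,
$$D(x\sigma)=\sum_{\{u,v\}\subset L}a_{uv}\,x\,\big((uv)\sigma-\sigma(uv)\big),\qquad x\in A_S\otimes E_\sigma .$$

**Proposition 2.** *This complex is exact at $A_S^i\otimes J_m$ whenever $|L|>2i+2m$.*

*Proof.* **Step 1: supports.** Call $x\sigma$ a *term* if $x$ is homogeneous for the partition grading of $A_S$. Its *support* consists of the letters of $L$ that are moved by $\sigma$ or lie in a non-singleton block of that partition. A term of $A^i_S\otimes J_m$ has support of size at most $2i+2m$.

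If $\sigma$ fixes both $u$ and $v$, it commutes with $(uv)$. Hence $D=D_0+D_1$, where $D_0$ preserves the support and $D_1$ adds one letter.

Write $\sigma[v,u]$ for $\sigma$ with the fixed letter $u$ inserted after $v$, so that $v\mapsto u\mapsto\sigma v$. Then
$$D_1(x\sigma)=\sum_{u\in L\setminus\mathrm{supp}}\ \ \sum_{v:\,\sigma v\ne v}(a_{u,\sigma v}-a_{uv})\,x\,\sigma[v,u]. \tag{3}$$

It suffices to prove exactness for $D_1$. Indeed, the part of a $D$-cocycle with largest support size is a $D_1$-cocycle. If it equals $D_1y$, subtracting $Dy$ lowers that size.

**Step 2: the resolution map.** For $j\in L\setminus\{0\}$, consider the map
$$S^{n-1}\times X_{S\setminus j}\to X_S$$
that moves the point $j$ a small distance off the point $0$, in the given direction. It pulls $\omega_{0j}$ back to the generator $\iota$ of $H^{n-1}(S^{n-1})$. For $u\neq0$ it pulls $\omega_{uj}$ back to $\omega_{u0}$, and it fixes the other generators.

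Write the pullback of $z\in A_S$ as $1\otimes\pi(z)+\iota\otimes r(z)$. Extend the algebra map $\pi$ to $E$, by $e_j\mapsto e_0$ for odd $n$ and by the identity for even $n$. On the ideal $A_S\otimes\varepsilon_{0j}E$, define
$$\mathrm{Res}(z\otimes\varepsilon_{0j}y)=r(z)\otimes\pi(y).$$
This is well defined, because $\varepsilon_{0j}y=0$ implies $\pi(y)=0$. It has two properties:

- **(a)** If $\{u,v\}\ne\{0,j\}$ and $x\in A_S\otimes\varepsilon_{0j}E$, then $\mathrm{Res}(a_{uv}x)=-\pi(a_{uv})\,\mathrm{Res}(x)$.
- **(b)** If $j$ is outside the support of $x\sigma$, then $\mathrm{Res}(a_{j0}x)=x$ and $\mathrm{Res}(a_{j,\sigma0}\,x)=0$.

For the last equality, note that $\sigma0\ne0$, so $\omega_{0j}$ does not occur. Also $\varepsilon_{j,\sigma0}E_\sigma=\varepsilon_{j0}E_\sigma$, so the residue is defined.

**Step 3: the homotopy.** For $0\in T\subset L$, let $Q_T$ be the $D_1$-subcomplex spanned by the terms whose support contains $T$. Take $j\in L\setminus T$. We show that the quotient map
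$$q:Q_T\to Q_T/Q_{T\cup j}$$
is null-homotopic.

If $\sigma0=j$ and $\sigma j\ne0$, put $h(x\sigma)=\mathrm{Res}(x)\,\bar\sigma$, where $\bar\sigma$ is obtained by deleting $j$ from its cycle. Otherwise put $h(x\sigma)=0$. The permutation $\bar\sigma$ still moves $0$, and $h$ removes exactly $j$ from the support.

We check that $hD_1+D_1h=-q$ on each term $x\sigma$.

1. *$j$ is outside the support.* Then $h(x\sigma)=0$. Only the summand $u=j$, $v=0$ of (3) survives $h$. By (b), it gives $-x\sigma$.

2. *$j$ is in the support and $\sigma0\ne j$.* Then $h$ kills $x\sigma$ and every summand of (3).

3. *$\sigma0=j$ and $\sigma j=b\ne0$.* Fix $u$ outside the support. The summand $v=0$ is killed by $h$. By (a), the summand $v=j$ is sent to
$$-(a_{ub}-a_{u0})\,\mathrm{Res}(x)\,\bar\sigma[0,u].$$
This cancels the summand $v=0$ of $D_1h(x\sigma)$. Each remaining summand cancels the one with the same $v$, again by (a). The summands of $D_1h(x\sigma)$ with $u=j$ vanish in the quotient.

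4. *$\sigma0=j$ and $\sigma j=0$.* Then $h(x\sigma)=0$, and only the summands with $v=j$ can survive $h$. Their images have coefficient $-(a_{u0}-a_{u0})=0$.

This proves the identity. It follows that $H(Q_{T\cup j})\to H(Q_T)$ is surjective in each bidegree. Iterating, $H(Q_L)\to H(Q_{\{0\}})$ is surjective. But $Q_{\{0\}}$ is the whole complex, while $Q_L$ is zero in bidegree $(i,m)$ when $|L|>2i+2m$. ∎

## 4. There is no equivariant connection on $p$ points

Let $P=\{0,\dots,p-1\}$, identified with $\mathbb F_p\subset K$. Let $G$ be the group generated by the permutation $g:v\mapsto v+1$.

### 4.1 Equivariant cochains and a filtration

For a bounded-below complex $Y$ of $K[G]$-modules, let $Y^{hG}$ be the total complex of group cochains $C^*(G;Y)$. Write $H^*(G;Y)$ for its cohomology.

This functor is exact and preserves quasi-isomorphisms. Through the cup product, it preserves dg algebras and dg modules. If $Y$ is a bounded complex of free $K[G]$-modules, then $H^*(G;Y)$ vanishes in high degrees.

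Let $S\supset P$, with $G$ fixing the other letters. Put $C=C^*(X_S)$. For $i\ge0$, define subcomplexes $B_i\subset Z_i\subset C$ as follows. Both contain all cochains of degree less than $i(n-1)$, and are zero in degrees greater than $i(n-1)$. In degree $i(n-1)$, $Z_i$ consists of the cocycles and $B_i$ of the coboundaries. Set both to zero for $i<0$. Then:

- $Z_i/B_i=A^i_S$, and $B_0=0$.
- $B_i/Z_{i-1}$ is acyclic.
- $Z_iZ_j\subset Z_{i+j}$, and $Z_iB_j+B_jZ_i\subset B_{i+j}$.

Let $N$ be $N_S$ or a truncation of it. For a $G$-stable length-graded ideal $V\subset N^+$, put
$$F^wV=\bigoplus_m Z_{m-w}\otimes V_m,\qquad F^w_+V=\bigoplus_m B_{m-w}\otimes V_m .$$
For $w\ge0$ these are dg ideals of $F^0N^+$, and $F^wV\supset F^w_+V\supset F^{w+1}V$.

Call an element $\alpha\in(C\otimes N^+)^{hG}$ of degree 1 *admissible* if its component of group degree 0 and length 1 is a cocycle representing $\omega$.

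The component of group degree $s$ and length $m$ has cochain degree $m(n-2)+1-s$. This is less than $m(n-1)$ unless $(s,m)=(0,1)$. So an admissible element lies in $(F^0N^+)^{hG}$ and reduces to $\omega$ modulo $(F^0_+N^+)^{hG}$.

### 4.2 An invariant element

For the rest of §4, take $S=P$.

**Lemma 3.** *For every $j\ge0$, the map $H^j(G;N_{p-1}^*)\to H^j(G;U_{p-1}^*)$ is nonzero.*

*Proof.* Let $\mathfrak b\subset U_{p-1}$ be spanned by the iterated commutators of $p-1$ generators whose edges form a spanning tree of $P$. This subspace is $G$-stable.

We first show that $\mathfrak b$ injects into $N$. By the defining relations, the subalgebra generated by the $t_{0j}$ is stable under every $\mathrm{ad}\,t_{uv}$. It therefore contains every iterated commutator in which some $t_{0j}$ occurs, and so contains $\mathfrak b$. By the partition grading, elements of $\mathfrak b$ are combinations of words $t_{0j_1}\cdots t_{0j_{p-1}}$ with distinct indices. These words map to generators of distinct summands $E_\sigma\sigma$. Injectivity follows.

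Now define
$$H_j=\sum_{i<j}\frac{t_{ji}}{j-i},\qquad \xi=[H_{p-1},[\dots,[H_2,t_{10}]\dots]]\in\mathfrak b,$$
with $\xi=t_{10}$ if $p=2$. For a cycle $\sigma$, consider the Parke–Taylor factor
$$c(\sigma)=\prod_{\sigma v\ne v}(\sigma v-v)^{-1}.$$
It satisfies
$$\Big(\frac1{j-\sigma v}-\frac1{j-v}\Big)\,c(\sigma)=-c(\sigma[v,j]).$$
Commuting with $H_j$ inserts the letter $j$, as in (3). By induction, the image of $\xi$ in $N$ is therefore
$$\pm\, e\sum_{p\text{-cycles }\sigma}c(\sigma)\,\sigma,\qquad e=\varepsilon_{p-1,0}\cdots\varepsilon_{10}.$$

The function $c$ is invariant under translation in $\mathbb F_p$. The element $e$ is also invariant, since $g$ has sign $1$ in $K$. So the image of $\xi$ is invariant, and by injectivity $\xi$ is invariant.

Let $\varphi\in N_{p-1}^*$ be the coefficient of $e\,g$. It is invariant, and $\varphi(\xi)=\pm c(g)=\pm1$. Evaluation at $\xi$ thus splits off $K\varphi$ as a trivial direct summand of $U^*_{p-1}$. The lemma follows, since $H^j(G;K)\ne0$. ∎

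### 4.3 The Borsuk–Ulam argument

**Proposition 4.** *No admissible $\alpha\in(C^*(X_P)\otimes N_P^+)^{hG}$ satisfies $d\alpha+\alpha^2=0$.*

*Proof.* For $0<i<p-1$, both $A^i$ and $N_i$ are free $K[G]$-modules. Indeed, $G$ fixes no nontrivial partition of $P$, and no permutation other than the powers of $g$.

Let $M$ be one of the left modules $K=N_0^*\subset N^*\subset U^*$, graded by length. Define
$$\mathrm{Kos}_w(M)=\Big(\bigoplus_m A^{w-m}\otimes M_m,\ \omega\cdot\Big).$$
The complex $\mathrm{Kos}_{p-1}(M)$ begins with $M_{p-1}$ and ends with $A^{p-1}$, and its other terms are free. In high degrees, and suppressing shifts, we get an exact sequence natural in $M$:
$$H^*(G;M_{p-1})\xrightarrow{\theta_M}H^*(G;A^{p-1})\xrightarrow{\ \eta_M\ }H^*(G;\mathrm{Kos}_{p-1}(M)).$$
By (2), $\theta_{U^*}$ is an isomorphism. By Lemma 3, $\theta_{N^*}\ne0$. Hence
$$\eta_{N^*}\text{ is not injective in any sufficiently high degree.}\tag{4}$$

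Now suppose that $\alpha$ exists. For $M=K$ or $N^*$, form the complexes
$$W_w(M)=\Big(\big(\textstyle\bigoplus_m Z_{w-m}\otimes M_m\big)^{hG},\ d+\alpha\cdot\Big).$$
The surjection $W_w(M)/W_{w-1}(M)\to\mathrm{Kos}_w(M)^{hG}$ is a quasi-isomorphism. To see this, filter its kernel by $m$, which $\alpha$ lowers. The graded pieces are acyclic because each $B_i/Z_{i-1}$ is.

For $0<w<p-1$, every term of $\mathrm{Kos}_w(M)$ is free. Also $W_0(K)=W_0(N^*)$. So
$$W_{p-2}(K)\to W_{p-2}(N^*)$$
induces an isomorphism on cohomology in high degrees.

The action of $G$ on the manifold $X_P$ is free. Thus $W_{p-1}(K)$ computes $H^*(X_P/G)$, which vanishes in high degrees. The connecting map
$$H^*(G;A^{p-1})\to H^*(W_{p-2}(K))$$
is therefore an isomorphism in high degrees, and so is its composite to $H^*(W_{p-2}(N^*))$. By naturality of connecting maps, this composite factors through $\eta_{N^*}$. This contradicts (4). ∎

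## 5. Proof of Theorem C

Suppose $X_L$ has a flat connection $\alpha'$ as in the theorem. Put
$$S=P\sqcup L,\qquad N=N_S/(N_S)_{>\ell},\qquad I=\ker\big(N\to N_L/(N_L)_{>\ell}\big).$$

Pull $\alpha'$ back to $X_S$. The result is strictly $G$-invariant. Add to it a cocycle representing the sum of the $\omega_{uv}\otimes s_{uv}$ over the pairs not contained in $L$, placed in group degree 0. This gives an admissible element $\alpha$.

Its curvature $\Omega=d\alpha+\alpha^2$ vanishes modulo $I$. It also vanishes modulo $F^0_+$, because $\omega$ is invariant and $\omega^2=0$. Hence
$$\Omega\in(F^0_+I)^{hG}.$$

We improve $\alpha$ by the usual correction step. Let $\mathfrak a\supset\mathfrak a'$ be dg ideals with $\mathfrak a^2\subset\mathfrak a'$ and $\Omega\in\mathfrak a$. Then $d_\alpha=d+[\alpha,-]$ is a differential on $\mathfrak a/\mathfrak a'$, and $\Omega$ is a 2-cocycle by the Bianchi identity. Replacing $\alpha$ by $\alpha+\beta$, with $\beta\in\mathfrak a$, changes $\Omega$ by $d_\alpha\beta$ modulo $\mathfrak a'$.

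All corrections below lie in $(F^0_+I)^{hG}$, so they preserve admissibility.

**Step 1: from $F^w_+I$ to $F^{w+1}I$, for $w\ge0$.** Interpolate by the ideals $F^{w+1}I+F^w_+I_{\ge m}$. Their successive quotients are
$$(B_{m-w}/Z_{m-w-1})\otimes I_m .$$
These are acyclic, and all of $F^0N^+$ acts on them by zero. So if $\Omega\in(F^w_+I)^{hG}$, finitely many corrections give $\Omega\in(F^{w+1}I)^{hG}$.

**Step 2: from $F^wI$ to $F^w_+I$, for $1\le w\le p-2$.** For $w\ge1$ we have $(F^wI)^2\subset F^{w+1}I$. The quotient complex in the correction step is $Y_w^{hG}$, where
$$Y_w=\Big(\bigoplus_i A_S^i\otimes I_{i+w},\ [\omega,-]\Big).$$
Its $i$-th term has degree $i-w(n-2)$.

Remove the letters of $P$ one at a time. This filters $I$, with quotients that are truncations of ideals $J$ as in §3, on sets of at least $k+1$ letters. By Proposition 2,
$$Y_w\text{ is exact at }A_S^i\otimes I_m\quad\text{if } 2i+2m\le k\text{ and }m<\ell. \tag{5}$$
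The condition $m<\ell$ ensures that truncation has no effect there.

In degrees at most 2, we have $i\le w(n-2)+2$ and $m\le w(n-1)+2<\ell$. Since $w\le p-2$ and $4n-6\ge2$,
$$2i+2m\le w(4n-6)+8\le(p-1)(4n-6)+6\le k .$$
So $Y_w$ is exact in degrees at most 2, and $H^2(G;Y_w)=0$. The correction is possible.

**Step 3: the last weight.** Alternating Steps 1 and 2 gives $\Omega\in(F^{p-1}I)^{hG}$.

In degrees at most 1, the terms of $Y_{p-1}$ have $m\le\ell-1$ and
$$2i+2m\le(p-1)(4n-6)+4\le k .$$
So $Y_{p-1}$ is exact in those degrees, by (5).

Consider a 2-cocycle in $Y_{p-1}^{hG}$. Its component of highest group degree $s$ takes values in cocycles of $Y_{p-1}$ of degree $2-s$. If $s>0$, exactness lets us remove this component by subtracting a coboundary. Repeating, we reach a cocycle of group degree 0. It lies in the degree 2 term of $Y_{p-1}$, which has length $\ell$.

One more correction therefore gives
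$$\Omega\in\big(F^{p-1}_+I+F^{p-1}I_\ell\big)^{hG}.$$

**Step 4: restriction to $p$ points.** Apply the equivariant projection $N\to N_P$. The algebra $N_P$ vanishes in lengths greater than $p-1$. So $I_\ell$ maps to zero, and so does $F^{p-1}_+I$, because $B_i=0$ for $i\le0$. The image of $\alpha$ thus has zero curvature.

Finally, pull back along the $G$-equivariant section $X_P\to X_S$ that places the points of $L$ at
$$\big(\max_{v\in P}|x_v|+j,\ 0,\dots,0\big),\qquad j=1,\dots,k.$$
We obtain an admissible element on $X_P$ with zero curvature. This contradicts Proposition 4, and proves Theorems C and A. ∎

## 6. The plane: proof of Theorem B

Now let $n=2$. The implication (3)⇒(1) is among the known results listed in §1.

For (1)⇒(2), take a flat connection $\alpha$ from Lemma 1. It is a singular 1-cochain with values in $\widehat U_k^+$. On a 2-simplex, flatness reads
$$(1+\alpha_{01})(1+\alpha_{12})=1+\alpha_{02}.$$
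Hence $1+\alpha$ defines a homomorphism on the fundamental group. It is a multiplicative expansion because $[\alpha_1]=\omega$.

For (2)⇒(3), restrict to $PB_4$, project to $\widehat U_4$, and pass to a residue field. It suffices to show that $PB_4$ has no multiplicative expansion over a field $K$ of characteristic $p$.

Let $\mathcal U$ be the quotient of $U_{\{1,2,3,4\}}$ by the central element $\sum t_{ij}$. It has a $\Sigma_5$-symmetric presentation, with generators $t_{ij}=t_{ji}$ for distinct $i,j\le5$ and relations
$$t_{ij}=t_{uv}+t_{uw}+t_{vw},\qquad[t_{ij},t_{uv}]=0\qquad\text{for }\{i,j,u,v,w\}=\{1,\dots,5\}.$$

Put $y=t_{12}$, $z=t_{23}$ and $t=t_{45}=-(t_{14}+t_{24}+t_{34})$. The standard basis of the chord algebra ([CG]; see [Sa, §2]) shows that multiplication gives an isomorphism
$$T\otimes K\langle y,z\rangle\cong\mathcal U,\qquad T=K\langle t_{14},t_{24},t_{34}\rangle,$$
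where both factors are free algebras. The operators $\mathrm{ad}\,y$ and $\mathrm{ad}\,z$ preserve $T$ and kill $t$.

**Lemma 5.** *If $\xi\in\mathcal U$ satisfies $[y,\xi],[z,\xi]\in[t,\mathcal U]$, then $\xi\in K[t]+[t,\mathcal U]$.*

*Proof.* We have $\mathcal U/[t,\mathcal U]=(T/[t,T])\otimes K\langle y,z\rangle$. Consider the component of $\xi$ of highest length in the second factor. It is killed by $1\otimes\mathrm{ad}\,y$ and $1\otimes\mathrm{ad}\,z$. Since $K\langle y,z\rangle$ has centre $K$, we conclude that $\xi\in T/[t,T]$.

The algebra $T$ is free on $x=t_{14}$, $s=t_{14}+t_{24}$ and $t$. The derivation $\mathrm{ad}\,y$ sends $x$ to $xs-sx$, and kills $s$ and $t$.

Within the span of the words containing $x$, those not beginning with $t$ span a complement to $[t,T]$. This complement is stable under $\mathrm{ad}\,y$. Moreover, $\mathrm{ad}\,y$ is injective on it. Indeed, the only term that moves the first $x$ to the right inserts $s$ just before it, and this operation on words is injective.

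Hence $\xi\equiv f(s,t)$ modulo $[t,T]$, for some noncommutative polynomial $f$.

The same argument for $z$ uses $t_{24}+t_{34}=-t-x$ in place of $s$. It gives $\xi\equiv f'(x,t)$ for some $f'$. The endomorphism of $T$ that kills $x$ and fixes $s$ and $t$ preserves $[t,T]$. Applying it gives $f(s,t)\equiv f'(0,t)\in K[t]$. ∎

Let $\Gamma$ be the pure mapping class group of the sphere with five punctures. Then $PB_4\cong\mathbb Z\times\Gamma$ and $H_1(\Gamma;K)=\mathcal U_1$. A Dehn twist $\tau_{ij}$ about a curve enclosing the punctures $i,j$ has class $t_{ij}$.

An expansion would therefore give a homomorphism $\rho:\Gamma\to\widehat{\mathcal U}^\times$ with $\rho(\tau_{ij})=1+t_{ij}+\cdots$.

**Claim.** *Each $\rho(\tau_{ij})$ is conjugate to a power series in $t_{ij}$.*

By symmetry, take $\{i,j\}=\{4,5\}$ and put $X=\rho(\tau_{45})-1$. Twists about disjoint curves supply elements $Y=y+\cdots$ and $Z=z+\cdots$ that commute with $X$.

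Suppose that, after conjugation and substitution into an invertible power series, we have
$$X=t+\xi+(\text{terms of length}>m),$$
where $\xi$ has length $m\ge2$. The length $m+1$ parts of $[X,Y]=[X,Z]=0$ show that $[y,\xi]$ and $[z,\xi]$ lie in $[t,\mathcal U]$. By Lemma 5, $\xi=\lambda t^m+[t,\zeta]$ with $\zeta$ of length $m-1$. Replacing $X$ by
$$(1+\zeta)(X-\lambda X^m)(1+\zeta)^{-1}$$
removes $\xi$. These corrections converge, which proves the claim.

For suitable curves, the lantern relation [FM] says that $\tau_{45}=\tau_{12}\tau_{13}\tau_{23}$. Apply $\rho$ and abelianize $\widehat{\mathcal U}$. The elements $t_{12},t_{13},t_{23}$ become independent commuting variables $a,b,c$. By the claim,
$$f_{45}(a+b+c)=f_{12}(a)\,f_{13}(b)\,f_{23}(c)$$
for power series $f_{ij}(a)=1+a+\cdots$.

Setting two of the variables to zero shows that all four series equal one series $f$. Then $f(a+b)=f(a)f(b)$, so $f(a)^p=f(pa)=1$. But in characteristic $p$ we have $f(a)^p=1+a^p+\cdots$. This contradiction proves Theorem B. ∎
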